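\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Risk}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Sharp minimax estimation of eigenvalues with heterogeneous noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of the eigenvalues of a symmetric matrix whose entries are observed with independent Gaussian errors of different sizes. Nothing is assumed about its rank, eigenvectors or eigengaps. For every matrix $S$ of noise variances, we prove that the minimax rate is $\|S\|_{\op}^{1/2}$ up to logarithmic factors, both for the largest eigenvalue and for the whole spectrum in supremum norm. This can be smaller, by a power of the dimension, than the error of the eigenvalues of the data matrix. The rate is attained by a method with no tuning parameters, which adds imaginary noise to the data and returns the real parts of the resulting eigenvalues. For a broad class of variance matrices, we also show that the minimax risk for the largest eigenvalue is asymptotically equal to $\|S\|_{\op}^{1/2}/2$. In particular, the minimax risk for the operator norm of an $n_1\times n_2$ matrix in standard Gaussian noise is asymptotically $(n_1n_2)^{1/4}/2$ whenever $\min(n_1,n_2)/\log^2(n_1+n_2)\to\infty$.
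\end{abstract}

\textit{Key words}: eigenvalue estimation; heteroskedasticity; high-dimensional data; minimax risk; variance profile

\section{Introduction}

Many questions about a large matrix are questions about its spectrum. The strength of the dominant factor in a panel, the stability of a linear system and the size of the difference between two weighted networks are all measured by eigenvalues or singular values. When the matrix is observed with noise, these quantities have to be estimated, and the corresponding quantities for the data matrix can be severely biased.

The entries of a data matrix are also rarely measured with equal precision. They may come from different instruments, or be averages over different numbers of replicates because some records are missing. The usual remedy for unequal variances is to standardise each observation, but that is not available here, since rescaling the entries of a matrix changes its eigenvalues.

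Our purpose is to determine how accurately the spectrum can be estimated in this situation. We observe $Y=M+X$, where $M$ is an unknown symmetric $n\times n$ matrix, and $X$ is a symmetric Gaussian matrix with independent entries whose variances are given by a \emph{variance profile} $S$. By Weyl's inequality, the eigenvalues of $Y$ are within $\|X\|_{\op}$ of those of $M$. This bound is at least of the order of the square root of the largest row sum of $S$, so it can be driven by a single noisy row. For rectangular matrices with equal variances, \citet{TV2024} found the optimal rate for the largest singular value, and showed that it can be faster than Weyl's inequality suggests. To our knowledge, the optimal rate for a general profile has remained open, and the optimal constant has not been known even for equal variances.

Section~\ref{Sec:Method} introduces two estimators. Both rest on the fact that if $W$ is an independent copy of $X$, then $X+\ii W$ is invariant in distribution under multiplication by a complex number of modulus one. Noise with this property creates no bias in an analytic function of the matrix. The first estimator consists of the real parts of the eigenvalues of $Y+\ii W$. The second averages over the artificial noise in order to attain the best constant.

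The main results are given in Section~\ref{Sec:Theory}. Writing $\Risk(S)$ for the minimax mean absolute error in estimating the largest eigenvalue, Theorems~\ref{Thm:Rate} and~\ref{Thm:Lower} show that for every profile,
\[
\frac{\|S\|_{\op}^{1/2}}{\log^3(en)}\lesssim \Risk(S)\lesssim \|S\|_{\op}^{1/2}\log^{1/2}(en).
\]
All $n$ eigenvalues can be estimated simultaneously at the cost of one more logarithm. The difficulty of the problem is therefore governed by the largest eigenvalue of $S$, which is a weighted average of its row sums. Both logarithms in the display disappear when $\|S\|_{\op}$ exceeds the Euclidean norm of every row of $S$ by a power of $n$. Moreover, under condition~\eqref{Eq:Regular} below, Theorems~\ref{Thm:Sharp} and~\ref{Thm:Lower} give
\[
\Risk(S)=\Bigl\{\frac12+o(1)\Bigr\}\|S\|_{\op}^{1/2}.
\]
Section~\ref{Sec:Examples} applies this formula to constant, rectangular, product, sparse and banded profiles, and Section~\ref{Sec:Extensions} considers unknown variances and the questions that remain. The proofs occupy Section~\ref{Sec:Proofs} and the Appendix.

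Most earlier work on this model concerns signals of low rank. With equal variances, a spike of rank one separates from the bulk of the spectrum above a critical size \citep{BBP2005,FP2007}, and for suitable priors cannot be detected reliably below it \citep{PWBM2018}. Thresholds for random low-rank signals in heterogeneous noise are studied by \citet{GKKZ2022} and \citet{DK2025}, and singular subspaces by \citet{ZCW2022}. The idea that a non-Hermitian matrix can have less biased eigenvalues is due to \citet{CCF2021}; see also \citet{CWC2021} and \citet{BCLQ2026}. These papers obtain small errors for sufficiently strong low-rank signals, whereas our bounds are uniform over all $M$. The order of $\E\|X\|_{\op}$ was determined by \citet{LvHY2018}.

Several of our tools have a history of their own. Imaginary noise was used for bias correction in measurement error models by \citet{S1989} and \citet{NS2002}. Unbiased estimation of polynomials and priors with matching moments are standard for non-smooth functionals \citep{LNS1999,CL2011}, and were applied to Schatten norms by \citet{TV2024}, the closest work to ours. The decomposition in Proposition~\ref{Prop:Moments} is modelled on the inequalities of \citet{H1979} and \citet{B1999}, and Lemma~\ref{Lem:Strip} is a relative of a perturbation bound of \citet{K1975}, with a hypothesis on eigenvalues in place of one on norms.

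The following notation is used throughout. We put $[n]:=\{1,\ldots,n\}$, and denote the standard basis vectors by $e_1,\ldots,e_n$. The operator and Frobenius norms are $\|\cdot\|_{\op}$ and $\|\cdot\|_{\F}$, and the Hadamard and Kronecker products are $\circ$ and $\otimes$. For $B\in\mathbb{C}^{n\times n}$, we write $\lambda_1(B)\geq\cdots\geq\lambda_n(B)$ for the \emph{real parts} of its eigenvalues, counted with algebraic multiplicity. For a random variable $\xi$ and $p\neq0$, let $\|\xi\|_{L^p}:=(\E|\xi|^p)^{1/p}$. The symbol $\lesssim$ hides a universal constant.

\section{Methodology}
\label{Sec:Method}

Let $n\geq2$, and let $S\in[0,\infty)^{n\times n}$ be symmetric and non-zero. We write $X\sim\mathcal{G}(S)$ if $X$ is symmetric and $(X_{jk})_{j\leq k}$ are independent, with $X_{jk}\sim N(0,S_{jk})$ for $j<k$ and $X_{jj}\sim N(0,2S_{jj})$. The factor of two on the diagonal is only a convention. We observe
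\begin{equation}
\label{Eq:Model}
Y=M+X,\qquad X\sim\mathcal{G}(S),
\end{equation}
where $S$ is known and $M\in\mathbb{R}^{n\times n}$ is an arbitrary symmetric matrix. Our first procedure is Algorithm~\ref{Algo:Imag}, whose cost is that of one eigenvalue computation.

\begin{algorithm}[htbp]
\KwIn{$Y\in\mathbb{R}^{n\times n}$, $S\in[0,\infty)^{n\times n}$}
Draw $W\sim\mathcal{G}(S)$, independently of $Y$\;
$\hat\lambda_j\leftarrow\lambda_j(Y+\ii W)$ for $j\in[n]$\;
\KwOut{$(\hat\lambda_1,\ldots,\hat\lambda_n)$}
\caption{\label{Algo:Imag}Spectrum estimation with imaginary noise}
\end{algorithm}

It may seem odd that this helps, since $\|X+\ii W\|_{\op}\geq\|X\|_{\op}$. To see the mechanism, suppose that $M=0$ and that the only noisy entries are the off-diagonal ones in the first row and column, each with variance one. Then $\lambda_1(Y)^2=\sum_{k\geq2}X_{1k}^2$ is of order $n$. In contrast, the square of each non-zero eigenvalue of $Y+\ii W$ is $\sum_{k\geq2}(X_{1k}+\ii W_{1k})^2$. These summands have mean zero, so the error falls from order $n^{1/2}$ to order $n^{1/4}$.

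Algorithm~\ref{Algo:Imag} doubles the total noise variance. To avoid this loss, our second procedure averages over $W$. Given $r\in\mathbb{N}$, let
\[
\nu:=\Bigl(\frac{2r+1}{2r-1}\Bigr)^{1/2},\qquad t:=\frac{r\log(en)}{\|S\|_{\op}^{1/2}},\qquad F(H):=\E\tr\exp\{t(H+\ii\nu W)\}
\]
for real symmetric $H$. The function $F$ is real-valued because $W$ and $-W$ have the same law. With $W'\sim\mathcal{G}(S)$ independent of $Y$, define
\begin{equation}
\label{Eq:T}
T_r:=\frac{1}{2rt}\log\E\Bigl\{F\bigl(Y+\sqrt{\nu^2-1}\,W'\bigr)^{2r}\Bigm|Y\Bigr\}.
\end{equation}
Here $F(Y+\sqrt{\nu^2-1}\,W')$ is unbiased for $\tr e^{tM}$, which determines $\lambda_1(M)$ to within $t^{-1}\log n$. An unbiased estimator can still be much smaller than its mean with high probability. The outer average in~\eqref{Eq:T} rules this out, and it inflates the noise only by the factor $\nu$, which is close to one for large $r$.

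\section{Theoretical guarantees}
\label{Sec:Theory}

Our bounds involve the quantities
\[
s:=\|S\|_{\op},\qquad b:=\max_{j\in[n]}\|Se_j\|_2,\qquad L:=\log(en),\qquad\kappa:=\frac{s}{bL}.
\]
Note that $\max_{j,k}S_{jk}\leq b\leq s\leq n^{1/2}b$. The ratio $\kappa$ is large when no single row is responsible for the norm of $S$. We begin with a guarantee that holds for every profile.

\begin{theorem}
\label{Thm:Rate}
In model~\eqref{Eq:Model}, the output of Algorithm~\ref{Algo:Imag} satisfies
\[
\E|\hat\lambda_1-\lambda_1(M)|\lesssim\sqrt{s+bL}\qquad\text{and}\qquad\E\max_{j\in[n]}|\hat\lambda_j-\lambda_j(M)|\lesssim L\sqrt{s+bL}.
\]
\end{theorem}

The first bound is of order $\sqrt s$ when $\kappa\geq1$, and is never of larger order than $\sqrt{sL}$. When $\kappa$ is large, the statistic~\eqref{Eq:T} yields an explicit leading constant, together with a confidence interval.

\begin{theorem}
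\label{Thm:Sharp}
In model~\eqref{Eq:Model}, let $r\in\mathbb{N}$ satisfy $264r^4\leq\kappa$. Then
\[
\E\Bigl|T_r-\frac{\sqrt s}{2}-\lambda_1(M)\Bigr|\leq\Bigl(\frac12+\frac7r\Bigr)\sqrt s
\]
and
\[
\mathbb{P}\biggl\{T_r-\Bigl(1+\frac6r\Bigr)\sqrt s\leq\lambda_1(M)\leq T_r+\frac{\sqrt s}{r}\biggr\}\geq1-\frac1n.
\]
\end{theorem}

To assess these results, define the minimax risk
\[
\Risk(S):=\inf_{\tilde\lambda}\sup_{M}\E|\tilde\lambda(Y)-\lambda_1(M)|,
\]
where the supremum is over all real symmetric matrices, and the estimator $\tilde\lambda$ may be randomised and may depend on $S$.

\begin{theorem}
\label{Thm:Lower}
The following bounds hold, even if $M$ is required to vanish wherever $S$ does.
\begin{enumerate}
\item[(a)] For every $S$, we have $\Risk(S)\gtrsim\sqrt b+\sqrt s/L^3$.
\item[(b)] For every $\delta>0$ there exists $c_\delta>0$ such that $\Risk(S)\geq c_\delta\sqrt s$ whenever $s\geq n^\delta b$.
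\item[(c)] Consider a sequence of profiles such that, for some fixed even integer $m\geq2$,
\begin{equation}
\label{Eq:Regular}
\kappa\to\infty\qquad\text{and}\qquad\log\frac{\tr(S^m)}{s^m}=o(\log\kappa).
\end{equation}
Then $\Risk(S)\geq\{1/2-o(1)\}\sqrt s$. Moreover, confidence intervals for $\lambda_1(M)$ whose coverage tends to one uniformly in $M$ have worst-case expected length at least $\{1-o(1)\}\sqrt s$.
\end{enumerate}
\end{theorem}

By part~(a), both bounds in Theorem~\ref{Thm:Rate} are optimal up to logarithmic factors for every profile. By part~(b), the first is optimal up to a constant depending on $\delta$ when $s\geq n^\delta b$. Finally, part~(c) and Theorem~\ref{Thm:Sharp}, with $r=\lfloor(\kappa/264)^{1/4}\rfloor$, show that under~\eqref{Eq:Regular},
\begin{equation}
\label{Eq:Exact}
\Risk(S)=\Bigl\{\frac12+o(1)\Bigr\}\sqrt s,
\end{equation}
and that the interval in Theorem~\ref{Thm:Sharp} is asymptotically shortest. The ratio $\tr(S^m)/s^m$ is an effective rank of the variance profile. It places no restriction on the signal.

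The priors in the lower bound are built from matrices $S\circ gg^\top$, with $g$ a Gaussian vector. Traces of low powers of the data can distinguish such a matrix from zero, especially when $\|S\|_{\F}$ is much larger than $s$. We therefore superpose many of them, and move their coefficients along a path on which the low-order power sums are constant while the largest coefficient changes.

\section{Examples}
\label{Sec:Examples}

\subsection{Equal variances}

If every entry of $S$ equals $\sigma^2$, then $s=n\sigma^2$, $b=n^{1/2}\sigma^2$ and $\tr(S^2)=s^2$, so $\Risk(S)\sim\sigma\sqrt n/2$. Here $\sqrt s=\sigma\sqrt n$ is the critical size for a spike of rank one. Theorem~\ref{Thm:Sharp} thus shows that, to first order, no signal of any rank leaves more uncertainty about its largest eigenvalue than one subcritical spike does.

For a rectangular signal $A\in\mathbb{R}^{n_1\times n_2}$, we take $n=n_1+n_2$ and $M=\bigl(\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\bigr)$, and dilate the data and the variances in the same way. Then $\lambda_1(M)=\|A\|_{\op}$. Theorem~\ref{Thm:Lower} applies because every symmetric matrix that vanishes wherever $S$ does has this form. With common variance $\sigma^2$, we have $s=\sigma^2\sqrt{n_1n_2}$, $\kappa=\sqrt{\min(n_1,n_2)}/L$ and $\tr(S^2)=2s^2$. The minimax risk for $\|A\|_{\op}$ is therefore
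\[
\Bigl\{\frac12+o(1)\Bigr\}\sigma(n_1n_2)^{1/4}
\]
whenever $\min(n_1,n_2)/L^2\to\infty$. This identifies the constant in the rate of \citet[Section~2.2]{TV2024}.

\subsection{Heterogeneous missingness}

Suppose that independent copies of~\eqref{Eq:Model} with constant profile $\sigma^2$ are recorded, with entries missing independently of the data. If entry $(j,k)$ is seen $N_{jk}\geq1$ times, then conditionally on these counts, the matrix of entrywise averages has profile $S_{jk}=\sigma^2/N_{jk}$. When the counts factorise into row and column effects, $S=ww^\top$ for some $w\in(0,\infty)^n$. In that case,~\eqref{Eq:Exact} gives $\Risk(S)\sim\|w\|_2/2$ provided that $\|w\|_2/(L\|w\|_\infty)\to\infty$.

For comparison, the plug-in estimator at $M=0$ has error
\[
\E|\lambda_1(X)|\geq\frac12\E\|X\|_{\op}\geq\frac12\max_{j\in[n]}\E\|Xe_j\|_2\gtrsim\bigl(\|w\|_1\|w\|_\infty\bigr)^{1/2}.
\]
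If $w_j$ is proportional to $j^{-\gamma}$ for a fixed $\gamma\in(0,1/2)$, this exceeds the minimax risk by a factor of order at least $n^{\gamma/2}$.

\subsection{Sparse and banded profiles}

Let $S$ be the adjacency matrix of a $d$-regular graph whose other eigenvalues are $O(\sqrt d)$, where $d\geq n^\delta$ for a fixed $\delta>0$. Then $s=d$ and $b=\sqrt d$, and~\eqref{Eq:Regular} holds for any even $m\geq2/\delta$. Hence $\Risk(S)\sim\sqrt d/2$.

Since independent noise can always be added, $\Risk(S)$ is non-decreasing in the entries of $S$. If $\kappa\to\infty$, it is therefore enough for~\eqref{Eq:Exact} that~\eqref{Eq:Regular} should hold for some entrywise smaller profile of norm $\{1-o(1)\}s$. This covers the band profile $S_{jk}=\mathbf{1}_{\{|j-k|\leq d\}}$ with $d<n$ and $d/L^2\to\infty$: keep only the first $\min\{n,\lceil d\log\kappa\rceil\}$ rows and columns, and take $m=2$.

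\section{Extensions}
\label{Sec:Extensions}

Knowledge of $S$ is not needed for Theorem~\ref{Thm:Rate} if the experiment is replicated. Indeed, if $Y_1$ and $Y_2$ are independent copies of~\eqref{Eq:Model}, then $(Y_1+Y_2)/2-M$ and $(Y_1-Y_2)/2$ are independent, each with law $\mathcal{G}(S/2)$. The conclusions of Theorem~\ref{Thm:Rate} therefore hold for
\[
\hat\lambda_j=\lambda_j\Bigl(\frac{1+\ii}{2}Y_1+\frac{1-\ii}{2}Y_2\Bigr),\qquad j\in[n].
\]
This estimator requires no simulation, and it is optimal up to logarithmic factors for all profiles at once.

Some finer questions are not settled here. For a completely general profile, our bounds differ by logarithmic factors, and we do not know whether the second condition in~\eqref{Eq:Regular} can be dropped. The statistic $T_r$ is defined by Gaussian integrals, and we make no claim about the cost of evaluating them. Finally, our proofs use Gaussianity throughout.

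\section{Proof of main results}
\label{Sec:Proofs}

For $\alpha=(j,k)\in[n]^2$, let $A_\alpha:=\sqrt{S_{jk}/2}\,(e_je_k^\top+e_ke_j^\top)$, and put $Z(z):=\sum_\alpha z_\alpha A_\alpha$. Let $x$ and $x'$ be independent standard Gaussian vectors indexed by $[n]^2$. We may take $X=Z(x)$ and $W=Z(x')$. From now on $z:=(x+\ii x')/\sqrt2$ and $Z:=Z(z)$, so that $Y+\ii W=M+\sqrt2Z$.

We recall some standard facts about Gaussian polynomials \citep[see][]{J1997}. Polynomials are always in the variables $z_\alpha$ and not their conjugates. Distinct monomials are orthogonal for $\langle f,g\rangle:=\E\{\overline{f(z)}g(z)\}$, and $\E|z_\alpha|^{2k}=k!$. Consequently, $\langle z_\alpha f,g\rangle=\langle f,\partial_\alpha g\rangle$, and
\begin{equation}
\label{Eq:Number}
\sum_\alpha\E|\partial_\alpha f|^2\leq\deg(f)\,\E|f|^2.
\end{equation}
For vector-valued polynomials $u_\alpha$, two applications of the adjoint relation give
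\begin{equation}
\label{Eq:Divergence}
\E\Bigl\|\sum_\alpha z_\alpha u_\alpha\Bigr\|_2^2=\sum_\alpha\E\|u_\alpha\|_2^2+\sum_{\alpha,\beta}\E(\partial_\beta u_\alpha)^*(\partial_\alpha u_\beta).
\end{equation}
The map $\W f(x):=\E\{f(x+\ii x')\mid x\}$ sends each monomial to the corresponding product of Hermite polynomials. Hence $\E\W f=f(0)$ and $\|\W f\|_{L^2}=\|f\|_{L^2}$, where $\W f$ is always evaluated at $x$ and $f$ at $z$.

A \emph{word of length} $\ell\geq0$ is a product $R_0ZR_1\cdots ZR_\ell$ in which $R_0,\ldots,R_\ell\in\mathbb{C}^{n\times n}$ are deterministic and have operator norm at most one. It is \emph{real} if every $R_i$ is real. We write
\[
\Lambda_k:=s+2kb\qquad\text{and}\qquad D_u:=\diag\bigl(S_{1u}^{1/2},\ldots,S_{nu}^{1/2}\bigr).
\]

\subsection{Proof of Theorem~\ref{Thm:Rate}}

All three theorems rely on the following bound, which says that each factor $Z$ in a word contributes about $\sqrt s$, however large $\|Z\|_{\op}$ may be.

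\begin{proposition}
\label{Prop:Word}
Let $V$ be a word of length $\ell\leq k$, let $g$ be a scalar polynomial of degree at most $k-\ell$, and let $P,Q\in\mathbb{C}^{n\times n}$ be positive semi-definite. Then
\[
\E\bigl(\|P^{1/2}VQ^{1/2}\|_{\F}^2|g|^2\bigr)\leq\Lambda_k^\ell\,\|P\|_{\F}\|Q\|_{\F}\,\E|g|^2.
\]
\end{proposition}

\begin{proof}
The case $\ell=0$ is immediate, so let $k\geq1$. We construct a positive semi-definite matrix $P'$ with $\|P'\|_{\F}\leq\Lambda_k\|P\|_{\F}$ such that
\begin{equation}
\label{Eq:OneStep}
\E\|P^{1/2}Zf\|_2^2\leq\E(f^*P'f)
\end{equation}
for every $\mathbb{C}^n$-valued polynomial $f$ of degree less than $k$. By~\eqref{Eq:Divergence}, the left-hand side equals $\E(f^*\Phi f)+\E\Theta$, where
\[
\Phi:=\sum_\alpha A_\alpha PA_\alpha\qquad\text{and}\qquad\Theta:=\sum_{\alpha,\beta}(A_\alpha\partial_\beta f)^*PA_\beta\partial_\alpha f.
\]
Writing $p:=(P_{11},\ldots,P_{nn})^\top$, we have $\Phi=\diag(Sp)+S\circ P^\top$, so $\|\Phi\|_{\F}\leq(s+b)\|P\|_{\F}$.

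To bound $\Theta$, put $f^{ju}:=(\partial_{(j,u)}f+\partial_{(u,j)}f)/\sqrt2$. Substituting the definition of $A_\alpha$ gives
\[
\Theta=\sum_{u,v}\sum_{j,l}f^{ju}_v\,(D_uPD_v)_{jl}\,\overline{f^{lv}_u}.
\]
Let $q_u:=\|D_uPD_u\|_{\op}$ and $\xi_{uv}:=(\sum_j|f_v^{ju}|^2)^{1/2}$. Since $\|D_uPD_v\|_{\op}\leq\sqrt{q_uq_v}$, we obtain
\[
|\Theta|\leq\sum_{u,v}\bigl(\sqrt{q_v}\,\xi_{uv}\bigr)\bigl(\sqrt{q_u}\,\xi_{vu}\bigr)\leq\sum_{u,v}q_v\xi_{uv}^2\leq2\sum_vq_v\sum_\alpha|\partial_\alpha f_v|^2.
\]
By~\eqref{Eq:Number}, inequality~\eqref{Eq:OneStep} now holds with $P':=\Phi+2(k-1)\diag(q)$. The bound on $\|P'\|_{\F}$ follows from
\[
\|q\|_2^2\leq\sum_u\|D_uPD_u\|_{\F}^2=\sum_{j,l}|P_{jl}|^2\sum_uS_{ju}S_{lu}\leq b^2\|P\|_{\F}^2.
\]

We now remove the factors of $V$ from the left, working with each column of $gVQ^{1/2}$. Removing $R_i$ replaces the current weight matrix $P$ with $R_i^*PR_i$, which does not increase its Frobenius norm. Removing $Z$ replaces it with $P'$. We are left with the upper bound $\tr(\tilde PQ)\E|g|^2$ for some $\tilde P$ with $\|\tilde P\|_{\F}\leq\Lambda_k^\ell\|P\|_{\F}$, and the Cauchy--Schwarz inequality completes the proof.
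\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Rate}]
Let $B\in\mathbb{C}^{n\times n}$ satisfy $\|e^{uB}\|_{\op}\leq1$ for all $u\geq0$. For $t>0$ and $w\in\mathbb{C}$, iterating Duhamel's formula gives
\begin{equation}
\label{Eq:Dyson}
e^{t(B+wZ)}=\sum_{\ell\geq0}w^\ell E_\ell,\qquad E_\ell:=\int e^{t_0B}Ze^{t_1B}\cdots Ze^{t_\ell B}\,dt_1\cdots dt_\ell,
\end{equation}
where the integral is over non-negative $t_0,\ldots,t_\ell$ that sum to $t$. Thus $E_\ell$ is an integral of words of length $\ell$ against a measure of mass $t^\ell/\ell!$. By Proposition~\ref{Prop:Word} with $P=Q=I_n$, and Lemma~\ref{Lem:Series} with $\epsilon=1$,
\[
\E\sup_{|w|\leq3}\|e^{t(B+wZ)}\|_{\F}\leq\sqrt n\sum_{\ell\geq0}\frac{(3t)^\ell}{\ell!}\bigl(\sqrt s+\sqrt{2\ell b}\bigr)^\ell\leq3\sqrt n\,e^{6t\sqrt s+198bt^2}.
\]
Let $\varrho(B):=\sup_{|w|\leq3}\max\{\lambda_1(B+wZ),0\}$. The spectral radius of $e^{t(B+wZ)}$ is $e^{t\lambda_1(B+wZ)}$, and it is at most the Frobenius norm. Jensen's inequality with $t=\sqrt{L/b}$ therefore gives
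\begin{equation}
\label{Eq:Abscissa}
\E\varrho(B)\leq6\sqrt s+198bt+\frac{\log(4\sqrt n)}{t}\lesssim\sqrt{s+bL}.
\end{equation}

By Lemma~\ref{Lem:Known}(a), applied to $e^{M+wZ}$, the function $w\mapsto\lambda_1(M+wZ)$ is subharmonic. Its average over the circle $|w|=\sqrt2$ is thus at least $\lambda_1(M)$. Since $e^{\ii\theta}Z$ has the same law as $Z$ for every real $\theta$, it follows that $\E\hat\lambda_1\geq\lambda_1(M)$. Hence
\[
\E|\hat\lambda_1-\lambda_1(M)|\leq2\,\E\{\hat\lambda_1-\lambda_1(M)\}_+\leq2\,\E\varrho\bigl(M-\lambda_1(M)I_n\bigr),
\]
and the first claim follows from~\eqref{Eq:Abscissa}.

For $|w|\leq3$, every eigenvalue of $M+wZ$ has imaginary part at most $\varrho(\ii M)+\varrho(-\ii M)$ in absolute value. As $2\sqrt2<3$, Lemma~\ref{Lem:Strip} shows that
\[
\max_{j\in[n]}|\hat\lambda_j-\lambda_j(M)|\lesssim L\{\varrho(\ii M)+\varrho(-\ii M)\}.
\]
The matrices $e^{\pm\ii uM}$ are unitary, so~\eqref{Eq:Abscissa} applies again and yields the second claim.
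\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Sharp}}

We need high moments of $\W(\tr V)$ for a word $V$ of length $\ell$. The usual hypercontractive bound loses a factor of $(2r-1)^{\ell/2}$, which would spoil the constant. The next two propositions avoid this loss.

\begin{proposition}
\label{Prop:Trace}
(a) If $V$ is a word of length $\ell\in[k]$ and $G$ is an $n\times n$ matrix of polynomials of degree at most $k-\ell$, then $\E|\tr(VG)|^2\leq2kb\,\Lambda_k^{\ell-1}\,\E\|G\|_{\F}^2$.

(b) If $m\in[k]$ is even, then $\E|\tr(Z^k)|^2\leq(2k)^m\tr(S^m)\Lambda_k^{k-m}$.
\end{proposition}

\begin{proof}
For a matrix $B$ of polynomials of degree less than $k$, it follows from~\eqref{Eq:Divergence}, the Cauchy--Schwarz inequality and~\eqref{Eq:Number} that
\begin{equation}
\label{Eq:Peel}
\E|\tr(ZB)|^2\leq k\sum_\alpha\E|\tr(A_\alpha B)|^2\leq2k\sum_{j,l}S_{jl}\E|B_{jl}|^2.
\end{equation}

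(a) We may absorb $R_0$ and $R_\ell$ into $G$ without increasing $\|G\|_{\F}$. The case $\ell=1$ then follows from~\eqref{Eq:Peel}. For $\ell\geq2$, write $V=ZUZ$, where $U$ is a word of length $\ell-2$. Apply~\eqref{Eq:Peel} first with $B=UZG$, and then to each entry $B_{jl}=\tr(ZGe_le_j^\top U)$. This gives
\[
\E|\tr(VG)|^2\leq4k^2\sum_{j,l,u,v}S_{jl}S_{uv}\E|G_{ul}U_{jv}|^2=4k^2\sum_{u,l}\E\bigl(\|D_lUD_u\|_{\F}^2|G_{ul}|^2\bigr).
\]
Since $\|D_u^2\|_{\F}\leq b$, Proposition~\ref{Prop:Word} bounds this by $4k^2b^2\Lambda_k^{\ell-2}\E\|G\|_{\F}^2$. The claim follows because $2kb\leq\Lambda_k$.

(b) Let $N^{(i)}$ be the matrix with entries $\E|(Z^i)_{jl}|^2$. Taking $B=Z^{i-1}e_le_j^\top$ in~\eqref{Eq:Peel} shows that $N^{(i)}\leq2kSN^{(i-1)}$ entrywise for $i\in[k]$. Therefore
\[
\E|\tr(Z^k)|^2\leq2k\tr\bigl(SN^{(k-1)}\bigr)\leq(2k)^m\tr\bigl(S^{m/2}N^{(k-m)}S^{m/2}\bigr).
\]
For $p\in[0,\infty)^n$, Proposition~\ref{Prop:Word} with $P=Q=\diag(p)$ gives $p^\top N^{(k-m)}p\leq\Lambda_k^{k-m}\|p\|_2^2$. It remains to sum this over the columns $p$ of $S^{m/2}$.
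\end{proof}

\begin{proposition}
\label{Prop:Moments}
If $V$ is a real word of length $\ell$ and $r\in\mathbb{N}$, then
\[
\|\W(\tr V)\|_{L^{2r}}\leq2n\bigl(\sqrt s+\sqrt{8r\ell b}\bigr)^\ell.
\]
\end{proposition}

\begin{proof}
We may assume that $\ell\geq1$ and, by cyclicity, that $\varphi:=\tr V=\tr(R_1Z\cdots R_\ell Z)$. For every polynomial $f$, we have $(\W\varphi)(\W f)=\W(\mathcal{M}f)$, where
\[
\mathcal{M}:=\sum_{I\subseteq[\ell]}\mathcal{M}_I,\qquad\mathcal{M}_I:=\sum_{\alpha_1,\ldots,\alpha_\ell}\tr(R_1A_{\alpha_1}\cdots R_\ell A_{\alpha_\ell})\prod_{i\in I}z_{\alpha_i}\prod_{i\notin I}\partial_{\alpha_i}.
\]
This is the product formula for Hermite polynomials. It follows by comparing coefficients in the identity $\W(e^{\xi\cdot z})\W(e^{\xi'\cdot z})=\W(e^{\xi\cdot z}e^{\xi\cdot\partial}e^{\xi'\cdot z})$, which holds because $\W(e^{\xi\cdot z})=e^{\xi\cdot x-\|\xi\|_2^2/2}$ for real $\xi$.

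Put $k:=r\ell$ and $\eta:=\sqrt{2kb/\Lambda_k}$. Let $\mathcal{P}_k$ be the space of polynomials of degree at most $k$, and take $f,g\in\mathcal{P}_k$ of unit norm. The map $\varphi(\partial):\mathcal{P}_k\to\mathcal{P}_{k-\ell}$ is adjoint to multiplication by $\varphi$. As $|\varphi|^2\leq n\|V\|_{\F}^2$, Proposition~\ref{Prop:Word} shows that its norm is at most $n\Lambda_k^{\ell/2}$. Hence $|\langle g,\mathcal{M}_If\rangle|\leq n\Lambda_k^{\ell/2}$ when $I=\emptyset$ or $I=[\ell]$.

Any other $I$ divides the cyclically ordered set $[\ell]$ into $2m\geq2$ runs, lying alternately inside and outside $I$. There are $2\binom{\ell}{2m}$ sets with $2m$ runs. Write $\varphi=\tr(V_1\cdots V_{2m})$ for the corresponding factorisation into real words of lengths $\ell_1,\ldots,\ell_{2m}\geq1$, with the odd-numbered runs in $I$. Then, with $u_{2m+1}:=u_1$,
\begin{equation}
\label{Eq:Runs}
\langle g,\mathcal{M}_If\rangle=\sum_{u_1,\ldots,u_{2m}\in[n]}\Bigl\langle\prod_{i\text{ odd}}V_i(\partial)_{u_iu_{i+1}}g,\ \prod_{i\text{ even}}V_i(\partial)_{u_iu_{i+1}}f\Bigr\rangle.
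\end{equation}
The map $h\mapsto\bigl(V_i(\partial)_{uv}h\bigr)_{u,v}$ from $\mathcal{P}_k$ to $\mathcal{P}_{k-\ell_i}^{n\times n}$ is adjoint to $G\mapsto\tr(V_iG^\top)$. By Proposition~\ref{Prop:Trace}(a),
\[
\sum_{u,v}\|V_i(\partial)_{uv}h\|_{L^2}^2\leq\eta^2\Lambda_k^{\ell_i}\|h\|_{L^2}^2\qquad\text{for all }h\in\mathcal{P}_k.
\]
In each of the two products in~\eqref{Eq:Runs}, every index $u_i$ occurs exactly once. The Cauchy--Schwarz inequality and $2m$ applications of the last bound thus give $|\langle g,\mathcal{M}_If\rangle|\leq\eta^{2m}\Lambda_k^{\ell/2}$. Summing over $I$, we find that
\[
|\langle g,\mathcal{M}f\rangle|\leq2n\Lambda_k^{\ell/2}(1+\eta)^\ell\leq2n\bigl(\sqrt s+\sqrt{8kb}\bigr)^\ell=:C_*.
\]
The polynomials $1,\mathcal{M}1,\ldots,\mathcal{M}^r1$ all belong to $\mathcal{P}_k$, so $\|\mathcal{M}^r1\|_{L^2}\leq C_*^r$. Finally,
\[
\|\W\varphi\|_{L^{2r}}^r=\|\W(\mathcal{M}^r1)\|_{L^2}=\|\mathcal{M}^r1\|_{L^2}\leq C_*^r.\qedhere
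\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sharp}]
Write $\lambda:=\lambda_1(M)$, recall that $t=rL/\sqrt s$, and let $f(x):=e^{-t\lambda}F\bigl(M+\nu Z(x)\bigr)$. By~\eqref{Eq:Dyson} with $B=M-\lambda I_n$, we have $f=\sum_{\ell\geq0}\nu^\ell\W(\tr E_\ell)$. Sums and expectations may be interchanged here, since the series is dominated by $ne^{t\nu\|X+\ii W\|_{\op}}$. In particular, $\E f=\tr e^{tB}\geq1$. Moreover, Proposition~\ref{Prop:Moments} and Lemma~\ref{Lem:Series} with $\epsilon=1/r$ give
\[
\|f\|_{L^{2r}}\leq6n\exp\Bigl[\max\bigl\{(1+1/r)\nu t\sqrt s,\ 88r^3\nu^2bt^2\bigr\}\Bigr].
\]
Since $\nu^2\leq3$, the second term in the maximum is at most $264r^4t\sqrt s/\kappa\leq t\sqrt s$. We also have $\nu\leq1+1/r$ and $6n\leq e^{2L}=e^{2t\sqrt s/r}$. Therefore
\begin{equation}
\label{Eq:fNorm}
\|f\|_{L^{2r}}\leq\exp\bigl\{(1+5/r)t\sqrt s\bigr\}.
\end{equation}

In the notation of Lemma~\ref{Lem:Known}(b), definition~\eqref{Eq:T} reads $e^{2rt(T_r-\lambda)}=U_{1/\nu}(f^{2r})(x)$. Jensen's inequality then shows that $\E e^{t(T_r-\lambda)}\leq\|f\|_{L^{2r}}$. For the other direction, apply that lemma with $p=-q=1/(2r)$, for which $(1-p)/(1-q)=\nu^{-2}$. This yields
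\[
\bigl\{\E e^{-t(T_r-\lambda)}\bigr\}^{-2r}=\|U_{1/\nu}(f^{2r})\|_{L^q}\geq\|f^{2r}\|_{L^p}=(\E|f|)^{2r}\geq1.
\]
By~\eqref{Eq:fNorm} and Markov's inequality, we deduce that for all $u\geq0$,
\[
\mathbb{P}(T_r<\lambda-u)\leq e^{-tu}\qquad\text{and}\qquad\mathbb{P}\bigl\{T_r>\lambda+(1+5/r)\sqrt s+u\bigr\}\leq e^{-tu}.
\]
The choice $u=\sqrt s/r$ proves the second claim, as $2e^{-L}\leq1/n$. Integrating the two tail bounds shows that $\E|T_r-\sqrt s/2-\lambda|\leq(1/2+5/r)\sqrt s+2/t$, and $2/t\leq2\sqrt s/r$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Lower}}

Let $a=(a_1,\ldots,a_N):[u_0,u_1]\to[0,1]^N$ be continuously differentiable, let $\omega\in(0,1)$, and let $g_1,\ldots,g_N\sim N_n(0,I_n)$ be independent of each other and of $X$. Define
\[
M_u:=\frac{\omega}{\sqrt s}\sum_{i=1}^Na_i(u)\,S\circ g_ig_i^\top,\qquad a_*(u):=\max_{i\in[N]}a_i(u),\qquad p_k(u):=\sum_{i=1}^Na_i'(u)a_i(u)^{k-1},
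\]
and let $\mathbb{Q}_u$ denote the law of $M_u+X$. The next two propositions describe how this law and the largest eigenvalue of $M_u$ vary along the path.

\begin{proposition}
\label{Prop:TV}
For every $J\in\mathbb{N}$, the total variation distance $\tau:=d_{\mathrm{TV}}(\mathbb{Q}_{u_0},\mathbb{Q}_{u_1})$ satisfies
\[
\tau\leq\frac12\int_{u_0}^{u_1}\biggl\{\sum_{k=1}^{J-1}|p_k(u)|\,\frac{\omega^k\|\tr(Z^k)\|_{L^2}}{s^{k/2}}+n\|a'(u)\|_1\Bigl(\frac{\omega^2\Lambda_J}{s}\Bigr)^{J/2}\biggr\}\,du.
\]
\end{proposition}

\begin{proof}
Fix a Borel set $\mathcal{A}$ of matrices and put $\phi(h):=\mathbb{P}\{Z(h+x)\in\mathcal{A}\}$ for real $h=(h_\alpha)$. Differentiating the Gaussian density shows that for every polynomial $f$ and every $h$,
\begin{equation}
\label{Eq:Smooth}
|f(\partial)\phi(h)|=\bigl|\E\bigl\{\mathbf{1}_{\{Z(h+x)\in\mathcal{A}\}}\W f(x)\bigr\}\bigr|\leq\|f\|_{L^2}.
\end{equation}
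In particular, all derivatives of $\phi$ are bounded. Let $\Gamma_k:=Z(\partial)^k\phi$, a function with values in $\mathbb{R}^{n\times n}$. By~\eqref{Eq:Smooth} and Proposition~\ref{Prop:Word} with $P=Q=vv^\top$, we have for all $h$ and all $v\in\mathbb{R}^n$ that
\begin{equation}
\label{Eq:Gamma}
|\tr\Gamma_k(h)|\leq\|\tr(Z^k)\|_{L^2}\qquad\text{and}\qquad|v^\top\Gamma_J(h)v|\leq\Lambda_J^{J/2}\|v\|_2^2.
\end{equation}

Now set $c_i:=\omega a_i(u)/\sqrt s$ and $h_\alpha:=\frac12\sum_ic_ig_i^\top A_\alpha g_i$. The definition of $A_\alpha$ gives $Z(h)=M_u$, so $\mathbb{Q}_u(\mathcal{A})=\E\phi(h)$ and
\[
\frac{d}{du}\mathbb{Q}_u(\mathcal{A})=\frac12\sum_{i=1}^Nc_i'\,\E\{g_i^\top\Gamma_1(h)g_i\}.
\]
The gradient of $h_\alpha$ with respect to $g_i$ is $c_iA_\alpha g_i$. Gaussian integration by parts therefore yields
\[
\E\{g_i^\top\Gamma_k(h)g_i\}=\E\tr\Gamma_k(h)+c_i\,\E\{g_i^\top\Gamma_{k+1}(h)g_i\}.
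\]
Applying this for $k=1,\ldots,J-1$, we obtain
\[
2\frac{d}{du}\mathbb{Q}_u(\mathcal{A})=\sum_{k=1}^{J-1}\frac{\omega^k}{s^{k/2}}\,p_k(u)\,\E\tr\Gamma_k(h)+\sum_{i=1}^Nc_i'c_i^{J-1}\E\{g_i^\top\Gamma_J(h)g_i\}.
\]
The result follows from~\eqref{Eq:Gamma} on integrating over $u$.
\end{proof}

\begin{proposition}
\label{Prop:Prior}
For every $u\in[u_0,u_1]$ and $\eta\in(0,1/2]$,
\[
\mathbb{P}\biggl\{\Bigl|\frac{\lambda_1(M_u)}{\omega\sqrt s}-a_*(u)\Bigr|>2\eta\biggr\}\leq2Nn\exp\Bigl(-\frac{\eta^2s}{18Nb}\Bigr)=:q_\eta.
\]
\end{proposition}

\begin{proof}
Let $|S|:=(S^2)^{1/2}$ and $v_j:=|S|^{1/2}e_j$, so that $\|v_j\|_2^2\leq\||S|e_j\|_2=\|Se_j\|_2\leq b$. Let $\gamma_j\in\mathbb{R}^N$ collect the $j$th coordinates of $g_1,\ldots,g_N$, and let $\Xi\in\mathbb{R}^{Nn\times n}$ have $j$th column $\gamma_j\otimes v_j$. With $H:=\diag\bigl(a(u)\bigr)\otimes\mathrm{sgn}(S)$, where the sign function acts on eigenvalues, we have
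\[
M_u=\frac{\omega}{\sqrt s}\,\Xi^\top H\Xi\qquad\text{and}\qquad\Xi\Xi^\top-I_N\otimes|S|=\sum_{j=1}^n(\gamma_j\gamma_j^\top-I_N)\otimes v_jv_j^\top.
\]
By rotational invariance, $\E(\gamma_j\gamma_j^\top-I_N)^k=d_kI_N$ for some $d_k\in\mathbb{R}$. Taking traces shows that for $k\geq2$,
\[
|d_k|\leq1+\frac{\E\|\gamma_j\|_2^{2k}}{N}=1+\prod_{i=1}^{k-1}(N+2i)\leq k!\,(3N)^{k-1}.
\]
Lemma~\ref{Lem:Known}(c) thus applies to the summands above and to their negatives, with $R=3Nb$, $\Sigma_j=2R\,I_N\otimes v_jv_j^\top$ and $\sigma^2=2Rs$. Outside an event of probability $q_\eta$, we therefore have $\|\Xi\Xi^\top-I_N\otimes|S|\|_{\op}\leq\eta s$.

Suppose that this bound holds. Then $\lambda_1(\Xi^\top H\Xi)\leq a_*(1+\eta)s$. By the Perron--Frobenius theorem, there is a unit vector $p$ with $Sp=sp$. Choose $i$ with $a_i=a_*$ and let $v:=e_i\otimes p$, so that $Hv=a_*v$. We can write $\Xi\Xi^\top v=\mu v+w$, where $w\perp v$, $\mu\geq(1-\eta)s$ and $\|w\|_2\leq\eta s$. The Rayleigh quotient of $\Xi^\top H\Xi$ at $\Xi^\top v$ equals
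\[
\frac{a_*\mu^2+w^\top Hw}{\mu}\geq a_*\Bigl(\mu-\frac{\eta^2s^2}{\mu}\Bigr)\geq a_*(1-2\eta)s,
\]
which gives the corresponding lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Lower}]
We use Le Cam's argument with two priors. Suppose that $\lambda_1(M)\leq c$ under the first and $\lambda_1(M)\geq c+\Delta$ under the second, where $\Delta>0$, in each case outside an event of probability $q$. Suppose also that the two marginal laws of $Y$ are at total variation distance $\tau$. Given an estimator, let $\bar\lambda$ be its projection onto $[c,c+\Delta]$. The sum of its two Bayes risks is at least $\E_0(\bar\lambda-c)+\E_1(c+\Delta-\bar\lambda)-2q\Delta$, so
\begin{equation}
\label{Eq:LeCam}
\Risk(S)\geq\frac\Delta2(1-\tau-2q).
\end{equation}
Similarly, under the first marginal law, an interval with uniform coverage $1-\alpha$ contains $[c,c+\Delta]$ with probability at least $1-2\alpha-2q-\tau$. By Proposition~\ref{Prop:Prior}, for the priors $M_{u_0}$ and $M_{u_1}$ we may take
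\begin{equation}
\label{Eq:Gap}
\Delta=\omega\sqrt s\,\bigl\{|a_*(u_1)-a_*(u_0)|-4\eta\bigr\}\qquad\text{and}\qquad q=q_\eta.
\end{equation}
All of the priors below vanish wherever $S$ does.

(a) Choose $j$ with $\|Se_j\|_2=b$. If $S_{jj}\geq b/2$, we compare $M=0$ with $M=S_{jj}^{1/2}e_je_j^\top$. Otherwise $b':=(\sum_{k\neq j}S_{jk}^2)^{1/2}\geq b/2$, and we compare $M=0$ with
\[
M=\sum_{k\neq j}\frac{\varepsilon_kS_{jk}}{\sqrt{b'}}(e_je_k^\top+e_ke_j^\top),
\]
where the $\varepsilon_k$ are independent uniform signs. In either case, the second prior has $\lambda_1(M)\geq\sqrt{b/2}$. The $\chi^2$-divergences are $e^{1/2}-1$ and $\prod_{k\neq j}\cosh(S_{jk}/b')-1\leq e^{1/2}-1$ respectively, so $\tau\leq1/2$. Hence $\Risk(S)\gtrsim\sqrt b$ by~\eqref{Eq:LeCam}.

This proves~(a) unless $s\geq CL^6b$ for a large universal constant $C$, so assume the latter. Take $N=J=\lceil4L\rceil$, $\omega=1/2$, $\eta=1/(8N^2)$ and
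\[
a_i(u):=\frac12\Bigl\{1+\cos\Bigl(\frac{2\pi i+u}{N}\Bigr)\Bigr\},\qquad u\in[0,\pi].
\]
For $k<N$, the sum $\sum_ia_i(u)^k$ does not depend on $u$, so $p_k=0$. Also $\|a'\|_1\leq1/2$, and $a_*(0)-a_*(\pi)=\sin^2\{\pi/(2N)\}\geq N^{-2}$. If $C$ is large enough, then $\Lambda_J\leq2s$ and $q_\eta\leq1/8$. Proposition~\ref{Prop:TV} now gives $\tau\leq n2^{-N/2}\leq1/4$, and we conclude from~\eqref{Eq:LeCam} and~\eqref{Eq:Gap} that $\Risk(S)\gtrsim\sqrt s/L^2$.

(b) The hypothesis forces $\delta\leq1/2$, and by~(a) we may assume that $n$ is large in terms of $\delta$. Use the path from Lemma~\ref{Lem:Path} with $\epsilon=1/4$ and $K=\lfloor\delta\log n/(2\log200)\rfloor$, so that $N\leq n^{\delta/2}$. Take $J=K+1$, $\eta=1/8$ and $\omega=200^{-6/\delta}/\sqrt2$. For large $n$, we have $\Lambda_J\leq2s$ and $q_\eta\leq1/8$, and Proposition~\ref{Prop:TV} gives $\tau\leq n^2\,200^{-6J/\delta}\leq1/n$. As $\Delta=\omega\sqrt s/4$, the claim follows from~\eqref{Eq:LeCam}.

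(c) Fix $\epsilon\in(0,1/8]$, and use the path from Lemma~\ref{Lem:Path} with $K=\lfloor\log\kappa/\{2\log(50/\epsilon)\}\rfloor$. Then $K\to\infty$ and $N\leq\sqrt\kappa\leq n$. Take $J=\lceil6L/\epsilon\rceil$, $\eta=\epsilon$ and $\omega=1-\epsilon$. Since $\Lambda_J/s=1+2J/(\kappa L)\to1$, we eventually have $\omega^2\Lambda_J/s\leq e^{-\epsilon}$ and $K\geq m$. By Propositions~\ref{Prop:TV} and~\ref{Prop:Trace}(b),
\[
\tau\leq\Bigl\{\frac{\tr(S^m)}{s^m}\Bigr\}^{1/2}\sum_{k>K}(2k)^{m/2}e^{-\epsilon k/2}+n^2e^{-3L}.
\]
The sum is $O(e^{-\epsilon K/4})$, while the factor in front of it is $e^{o(K)}$ by~\eqref{Eq:Regular}. Hence $\tau\to0$. Moreover, $q_\eta\leq2n^2\exp(-\epsilon^2L\sqrt\kappa/18)\to0$, and $\Delta=(1-\epsilon)(1-5\epsilon)\sqrt s$. Both claims follow from the first paragraph of the proof, because $\epsilon$ can be taken arbitrarily small.
\end{proof}

\appendix

\section{Auxiliary lemmas and proofs}

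\begin{lemma}
\label{Lem:Series}
For $a,c,t\geq0$ and $\epsilon\in(0,1]$,
\[
\sum_{\ell\geq0}\frac{t^\ell}{\ell!}\bigl(a+\sqrt{c\ell}\bigr)^\ell\leq3\exp\bigl[\max\{(1+\epsilon)at,\ 11ct^2/\epsilon^2\}\bigr].
\]
\end{lemma}

\begin{proof}
We have $a+\sqrt{c\ell}\leq\max\{(1+\epsilon)a,2\sqrt{c\ell}/\epsilon\}$ and $\ell^\ell\leq e^\ell\ell!$. With $y:=2t\sqrt{ec}/\epsilon$, the series is therefore at most $e^{(1+\epsilon)at}+\sum_{\ell}y^\ell/\sqrt{\ell!}$. By the Cauchy--Schwarz inequality with weights $2^{-\ell}$, the last sum is at most $\sqrt2e^{y^2}$. Finally, $4e<11$.
\end{proof}

\begin{lemma}
\label{Lem:Strip}
Let $M\in\mathbb{R}^{n\times n}$ be symmetric, let $B\in\mathbb{C}^{n\times n}$ and let $\delta>0$. Suppose that whenever $|w|\leq2$, every eigenvalue $\zeta$ of $M+wB$ satisfies $|\im\zeta|\leq\delta$. Then
\[
\max_{j\in[n]}|\lambda_j(M+B)-\lambda_j(M)|\leq20\delta\{1+\log(n+1)\}.
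\]
\end{lemma}

\begin{proof}
By rescaling, assume that $\delta=1/20$. Let $\Psi(\zeta):=(1+e^{-2\zeta})^{-1}$, so that $\Psi'(\zeta)=1/(2\cosh^2\zeta)$. For $\zeta=u+\ii v$ with $|v|\leq1/20$, we have $|\arg\cosh\zeta|\leq|v|$, and hence
\begin{equation}
\label{Eq:Psi}
|\im\Psi(\zeta)|=\frac{|\sin2v|}{4|\cosh\zeta|^2}\leq\frac{\cos2v}{20|\cosh\zeta|^2}\leq\frac{\re\Psi'(\zeta)}{10}.
\end{equation}
Since $\re e^{-2\zeta}>0$ and $\Psi(\zeta)+\Psi(-\zeta)=1$, we also have
\begin{equation}
\label{Eq:Step}
\max(0,1-e^{-2u})\leq\re\Psi(\zeta)\leq\min(1,e^{2u}).
\end{equation}

For $t\in\mathbb{R}$, the functions $H_t(w):=\tr\Psi(M+wB-tI_n)$ and $G_t(w):=\tr\Psi'(M+wB-tI_n)$ are holomorphic in a neighbourhood of $\{|w|\leq2\}$. By~\eqref{Eq:Psi} and the mean value property, the average of $|\im H_t|$ over the circle $|w|=2$ is at most $G_t(0)/10$. For $k\geq1$, the $k$th Taylor coefficient of $H_t$ has modulus at most $2^{1-k}$ times this average. Thus $|H_t(1)-H_t(0)|\leq G_t(0)/5$.

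Now $\frac{d}{dt}H_t(0)=-G_t(0)$, and $G_{t'}(0)\geq e^{-2|t'-t|}G_t(0)$ because $|\Psi''|\leq2\Psi'$ on $\mathbb{R}$. It follows that $H_{t-1}(0)-H_t(0)\geq\frac12(1-e^{-2})G_t(0)$, and so $\re H_t(1)\leq H_{t-1}(0)$.

Suppose that $\lambda_j(M+B)=\lambda_j(M)+1+2h$ for some $h>0$. Taking $t=\lambda_j(M)+1+h$ and using~\eqref{Eq:Step}, we obtain
\[
j(1-e^{-2h})\leq\re H_t(1)\leq H_{t-1}(0)\leq j-1+(n-j+1)e^{-2h}.
\]
Therefore $2h\leq\log(n+1)$. The bound in the other direction follows on replacing $(M,B)$ with $(-M,-B)$.
\end{proof}

\begin{lemma}
\label{Lem:Path}
Let $\epsilon\in(0,1/4]$ and $K\in\mathbb{N}$. There exist $N\leq(50/\epsilon)^K$ and a continuously differentiable path $a:[\epsilon,1]\to[0,1]^N$ such that, for every $u$, we have $a_*(u)=u$ and $\|a'(u)\|_1\leq N$, while $p_k(u)=0$ for $k\leq K$ and $0\leq p_k(u)\leq1$ for $k>K$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}$ be the set of $y\in\mathbb{R}^K$ with $|y_j-(j-1/2)\epsilon/K|\leq\epsilon/(4K)$ for all $j$. On $\mathcal{B}$, we have $y_j\in(0,\epsilon)$ and $|y_i-y_j|\geq|i-j|\epsilon/(2K)$. For $u\in[\epsilon,1]$, the Lagrange basis polynomials $\ell_j(u;y):=\prod_{i\neq j}(u-y_i)/(y_j-y_i)$ therefore satisfy
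\[
|\ell_j(u;y)|\leq\frac{(2K/\epsilon)^{K-1}}{(j-1)!\,(K-j)!}\leq\frac{(4K/\epsilon)^{K-1}}{(K-1)!}\leq\frac\epsilon4\Bigl(\frac{4e}{\epsilon}\Bigr)^K.
\]
Let $D:=\lceil K(4e/\epsilon)^K\rceil$, and solve the system $y_j'(u)=-\ell_j\bigl(u;y(u)\bigr)/D$, starting from the centre of $\mathcal{B}$ at $u=\epsilon$. Since $|y_j'|\leq\epsilon/(4K)$ on $\mathcal{B}$, the solution exists and remains in $\mathcal{B}$ up to $u=1$.

Let $a(u)$ consist of one copy of $u$ and $D$ copies of each $y_j(u)$. Then $a_*(u)=u$, $\|a'\|_1\leq N$ and $N=1+KD\leq3K^2(4e/\epsilon)^K\leq(50/\epsilon)^K$. Furthermore,
\[
p_k(u)=u^{k-1}-\sum_{j=1}^K\ell_j(u;y)y_j^{k-1}
\]
is the error at $u$ in interpolating a monomial of degree $k-1$ at $K$ nodes. It vanishes for $k\leq K$. For $k>K$, the divided difference form of the error gives
\[
p_k(u)=h_{k-1-K}(u,y_1,\ldots,y_K)\prod_{j=1}^K(u-y_j),
\]
where $h_d$ denotes the sum of all monomials of degree $d$. As $0<y_j<u$, we have $0\leq h_d(u,y)\leq u^d\prod_j(1-y_j/u)^{-1}$, and hence $0\leq p_k(u)\leq u^{k-1}\leq1$.
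\end{proof}

The last lemma records the three published inequalities used above.

\begin{lemma}
\label{Lem:Known}
(a) \citep{V1968} If $G:\mathbb{C}\to\mathbb{C}^{n\times n}$ is holomorphic, then the logarithm of the spectral radius of $G(w)$ is subharmonic in $w$.

(b) \citep{B1982} Let $x,x'$ be independent standard Gaussian vectors, let $h\geq0$ be integrable for their common law, and put $U_\rho h(x):=\E\{h(\rho x+\sqrt{1-\rho^2}\,x')\mid x\}$. If $q<0<p<1$ and $0\leq\rho\leq\sqrt{(1-p)/(1-q)}$, then $\|U_\rho h\|_{L^q}\geq\|h\|_{L^p}$.

(c) \citep[Theorem~6.2]{T2012} Let $B_1,\ldots,B_n$ be independent, centred, symmetric $d\times d$ random matrices. Suppose that $\E B_j^k\preceq\frac{k!}{2}R^{k-2}\Sigma_j$ for all integers $k\geq2$, where $R>0$ and each $\Sigma_j$ is positive semi-definite. With $\sigma^2:=\|\sum_j\Sigma_j\|_{\op}$, we have for all $u\geq0$ that
\[
\mathbb{P}\Bigl\{\lambda_1\Bigl(\sum_jB_j\Bigr)\geq u\Bigr\}\leq d\exp\Bigl\{-\frac{u^2}{2(\sigma^2+Ru)}\Bigr\}.
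\]
\end{lemma}

\end{document}
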